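\documentclass{article}

\usepackage{times}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}

\begin{document}

\title{The Optimal Size of Strictly Nonblocking Switching Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How many crosspoints does a strictly nonblocking network with $N$ inputs, $N$
outputs and $k$ stages need? Clos showed in 1953 that
$O(N^{1+1/\lceil k/2\rceil})$ suffice for fixed $k$. The best lower bound,
proved by Friedman in 1988, is $\Omega(N^{1+1/(k-1)})$, which leaves a
polynomial gap for every $k\geq 4$.

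We close the gap. The minimum size is $\Theta(kN^{1+1/\lceil k/2\rceil})$, with
absolute constants, whenever $\lceil k/2\rceil\leq\ln N$. For three stages we
also determine the leading constant: the minimum is $(4\sqrt2+o(1))N^{3/2}$, so
the $3$-stage Clos network is asymptotically optimal among all networks of its
depth. With no restriction on the depth, we prove that $(6-o(1))N\log_2N$
crosspoints are necessary. This exceeds the size of the Bene\v{s} network, so
strictly nonblocking networks are asymptotically more expensive than
rearrangeable ones.

All three lower bounds come from a characterization of blocking which holds in
every acyclic network. An adversary may choose partial routes on the input side
and on the output side separately, and a stable matching then turns them into
a legal blocking state.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
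\section{Introduction}
\label{sec:intro}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The theory of nonblocking switching began with Clos's discovery
\cite{clos} that three stages of small crossbars can do the work of one
$N\times N$ crossbar. His network has about $4\sqrt2N^{3/2}$ crosspoints and is
{\em strictly nonblocking}: any idle input can be connected to any idle output,
however the existing connections were routed. With $2j-1$ stages, for fixed $j$,
his construction has $O(N^{1+1/j})$ crosspoints. Allowing the number of stages to
grow, Cantor \cite{cantor} reached $O(N\log^2N)$, and Bassalygo and Pinsker
\cite{bp} reached $O(N\log N)$, the order of Shannon's lower bound
\cite{shannon}.

Much of the later work fixes an architecture and asks how many components make it
nonblocking. Ngo, Rudra, Le and Nguyen \cite{nrln} unified many such analyses for
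Clos and multilog networks, by bounding the number of components an adversary
can block with a linear program and its dual. Results of this kind give the cost
of a design. They leave open whether some other design is cheaper.

Let $s_k(N)$ be the minimum number of crosspoints of {\em any} strictly nonblocking
$N\times N$ network with at most $k$ stages. Pippenger and Yao \cite{py} proved
an $\Omega(N^{1+1/k})$ bound that holds even for rearrangeable networks.
Friedman \cite{friedman} improved it in the strictly nonblocking case. To our
knowledge the best bounds for fixed $k\geq2$ have since been
\[
 \Omega\bigl(N^{1+1/(k-1)}\bigr)\ \leq\ s_k(N)\ \leq\
 O\bigl(N^{1+1/\lceil k/2\rceil}\bigr),
\]
which agree only for $k\leq3$. For the two weaker kinds of nonblocking networks,
rearrangeable \cite{py} and wide-sense \cite{ffp}, the exponent has been known to
be $1+1/k$ since the 1980s.

A lower bound has to construct a blocking state in a network about which nothing
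is known except its size and depth. The difficulty is that each blocking connection needs
both an input and an output, and the paths chosen on one side interfere with those
needed on the other. We avoid this difficulty in two steps.
\begin{itemize}
\item First, we choose for each output a family of disjoint paths leaving the
inputs, and for each input a family of disjoint paths entering the outputs.
The families are chosen independently, either greedily or from a linear program. If the
network is small, then for some request neither terminal is used by the family
chosen for the other.
\item Second, we read the two families of that request as {\em preferences} of the
vertices. A stable matching for these preferences is a legal state, and its
stability implies that the request is blocked.
\end{itemize}

This strategy gives three results. The first (Theorem \ref{thm:depth}) is the
full tradeoff between size and depth: if $j=\lceil k/2\rceil\leq\ln N$, then
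\[
 \tfrac14\,jN^{1+1/j}\ \leq\ s_k(N)\ \leq\ 180\,jN^{1+1/j}.
\]
Thus Clos's exponent is optimal for every number of stages (see Table
\ref{tab:exp}). The new part is the lower bound. The upper bound is the
construction of \cite{bp} with a suitable radix.

\begin{table}[t]
\centering
\begin{tabular}{l|cccccc}
number of stages $k$ & $3$ & $4$ & $5$ & $6$ & $7$ & $8$\\
\hline
lower bound of Friedman \cite{friedman} & $3/2$ & $4/3$ & $5/4$ & $6/5$ & $7/6$ & $8/7$\\
lower bound of this paper & $3/2$ & $3/2$ & $4/3$ & $4/3$ & $5/4$ & $5/4$\\
upper bound of Clos \cite{clos} & $3/2$ & $3/2$ & $4/3$ & $4/3$ & $5/4$ & $5/4$
\end{tabular}
\caption{The exponent of $N$ in the bounds on $s_k(N)$.}
\label{tab:exp}
\end{table}

The second result (Theorem \ref{thm:three}) is that for three stages even Clos's
constant is optimal:
\[
 s_3(N)=4\sqrt2\,N^{3/2}+O(N^{5/4}).
\]
The competing networks need not be regular, layered, or made of crossbars.

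The third result (Theorem \ref{thm:unbounded}) is that every strictly nonblocking
network, of whatever depth, has at least $(6-o(1))N\log_2N$ crosspoints. The earlier
lower bounds we know of for unrestricted depth, such as \cite{shannon,pip80},
apply to rearrangeable networks too. They therefore cannot exceed the size
$(6+o(1))N\log_3N\approx3.79N\log_2N$ of Bene\v{s}-type networks
\cite{benes,pip78}. Our bound separates the two classes. For comparison, strictly
nonblocking networks of size $(90+o(1))N\log_3N$ exist \cite{pip78}. We do not
determine the leading constant for unrestricted depth, or for fixed $k\geq4$.

The second step of our strategy uses the Gale--Shapley theorem \cite{gs}, in the
way it is used in the theory of stable flows of Ostrovsky \cite{ostrovsky} and
Fleiner \cite{fleiner}. The vertex gadget in the proof of Theorem \ref{thm:block}
is Fleiner's, and the merging of two path families is in the spirit of Pym's
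linkage theorem \cite{pym}. We are not aware of an earlier use of stable matchings
to bound the size of nonblocking networks.

Section \ref{sec:prelim} fixes the model. Section \ref{sec:block} characterizes
blocking and derives a counting inequality. Sections \ref{sec:depth},
\ref{sec:three} and \ref{sec:unbounded} prove the three results in turn.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}
\label{sec:prelim}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

All paths are directed, and a single vertex is a path of length $0$. We write
$\Gamma^+(v)$ and $\Gamma^-(v)$ for the sets of out- and in-neighbors of a vertex
$v$, and $d^+(v)$ and $d^-(v)$ for their sizes. The vertex set of a path or family of
paths $\cP$ is $V(\cP)$.

\subsection{Switching networks}

We use the standard graph model. An {\em $N\times N$ network} is a finite acyclic
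directed graph with $N$ distinguished {\em inputs} of in-degree $0$ and $N$ other
distinguished vertices, the {\em outputs}, of out-degree $0$. The remaining vertices
are {\em internal}. Parallel edges are of no use, and we assume there are none.
A {\em route} is a path from an input to an output. The {\em size} of the network
is its number of edges, and its {\em depth} is the maximum length of a route.

A {\em state} is a set of vertex-disjoint routes. Vertices on these routes are
{\em busy} and all others are {\em idle}. A {\em request} is a pair $(a,b)$
consisting of an input and an output. A state {\em blocks} $(a,b)$ if $a$ and $b$ are
idle but every route from $a$ to $b$ contains a busy vertex. The network is
{\em strictly nonblocking} (SNB) if no state blocks any request. Let $s_k(N)$ be the
minimum size of an $N\times N$ SNB network of depth at most $k$, and let
$s(N)=\min_ks_k(N)$.

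Two weaker notions appear only in comparisons. A network is {\em rearrangeable} if
every bijection from the inputs to the outputs is realized by a state. It is
{\em wide-sense nonblocking} if some routing algorithm never meets a blocked request
as connections arrive and depart.

A route is {\em chordless} if the network has no edges between its vertices other than
the route's own. A shortest idle route from $a$ to $b$ is chordless. Hence, to block a
request it suffices to meet all of its chordless routes.

\subsection{Networks made of crossbars}

For a network built from crossbars, the vertices are the links and the edges are the
crosspoints. A crossbar becomes a complete bipartite graph from its incoming links to its
outgoing links, and the depth is the number of stages.

The Clos network $C(n,m,r)$ has $r$ first-stage crossbars of size $n\times m$, $m$
middle crossbars of size $r\times r$, and $r$ last-stage crossbars of size $m\times n$,
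with one link between any two crossbars in consecutive stages. Its size is
$m(2nr+r^2)$, and it is SNB when $m\geq2n-1$ \cite{clos}. Deleting inputs and outputs
preserves the SNB property. Taking $n=\lceil\sqrt{N/2}\,\rceil$, $m=2n-1$ and
$r=\lceil N/n\rceil$ therefore gives
\begin{equation}
 s_3(N)\leq4\sqrt2\,N^{3/2}+O(N).
 \label{eqn:clos}
\end{equation}

\subsection{Routes and degree products}

For a route $R$, let $w(R)$ be the number of edges with at least one end on $R$.

\begin{prop}
Let $G_N$ be an $N\times N$ SNB network. For $t=N,N-1,\dots,1$, choose any route
$R_t$ of $G_t$ and let $G_{t-1}=G_t-V(R_t)$. Then each $G_t$ is a $t\times t$ SNB
network, and the size of $G_N$ is at least $\sum_{t=1}^Nw(R_t)$, where $w(R_t)$ is
computed in $G_t$.
\label{prop:peel}
\end{prop}
\begin{proof}
A route contains exactly one input and one output. If a state of $G_{t-1}$ blocked a
request, then together with $R_t$ it would block the same request in $G_t$. Passing
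from $G_t$ to $G_{t-1}$ deletes $w(R_t)$ edges.
\end{proof}

For a path $\pi=v_0v_1\cdots v_l$, define
\[
 D^+(\pi)=\prod_{i=0}^{l-1}d^+(v_i),\qquad D^-(\pi)=\prod_{i=1}^{l}d^-(v_i).
\]
The following is a form of Kraft's inequality.

\begin{prop}
Let $\theta>1$. Suppose that the paths of a family all start at the same vertex, all have
$D^+<\theta$, and none is a proper prefix of another. Then there are fewer than $\theta$
of them. The same holds for paths ending at the same vertex, with $D^-$ and suffixes.
\label{prop:kraft}
\end{prop}
\begin{proof}
A walk which repeatedly takes a uniformly random outgoing edge begins with $\pi$ with
probability $1/D^+(\pi)>1/\theta$, and these events are disjoint. For the second statement,
walk backwards.
\end{proof}

For an input $a$ and $\theta>1$, consider the paths from $a$ which have $D^+<\theta$ and
have no one-edge extension with $D^+<\theta$. Let $F_a(\theta)$ be the set of their last
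vertices. Symmetrically, for an output $b$, let $B_b(\theta)$ be the set of first vertices
of the maximal paths to $b$ with $D^-<\theta$.

\begin{prop}
We have $|F_a(\theta)|<\theta$ and $|B_b(\theta)|<\theta$. On any route from $a$ to $b$,
the longest prefix with $D^+<\theta$ ends in $F_a(\theta)$, and the longest suffix with
$D^-<\theta$ starts in $B_b(\theta)$.
\label{prop:frontier}
\end{prop}
\begin{proof}
The size bounds follow from Proposition \ref{prop:kraft}. All one-edge forward extensions
of a path have the same value of $D^+$. So if a prefix cannot be extended along the route
while keeping $D^+<\theta$, then it cannot be so extended at all. Suffixes are symmetric.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Results on blocking in arbitrary networks}
\label{sec:block}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

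\subsection{Constructing a blocking state}

\begin{defn}
An {\em input linkage} is a family of vertex-disjoint paths, each starting at an input.
An {\em output linkage} is a family of vertex-disjoint paths, each ending at an output.
\end{defn}

In the next theorem the two linkages may have different numbers of paths, and they may
intersect each other in any way.

\begin{thm}
A request $(a,b)$ is blocked by some state if and only if there are an input linkage $\cP$
with $a\notin V(\cP)$ and an output linkage $\cQ$ with $b\notin V(\cQ)$ such that
\begin{itemize}
\item[$(*)$] on every chordless route from $a$ to $b$, some vertex of $V(\cP)$ occurs at or
before some vertex of $V(\cQ)$.
\end{itemize}
\label{thm:block}
\end{thm}
\begin{proof}
A blocking state can serve as both $\cP$ and $\cQ$. Conversely, let $\cP$ and $\cQ$ be
given. In $(*)$ the earlier vertex is not $a$ and the later one is not $b$, so both are
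internal. We may therefore remove $b$ from $\cP$ and $a$ from $\cQ$, if they occur. Both
linkages then lie in the graph $H$ obtained from the network by deleting $a$ and $b$.

{\bf The matching problem.} Form a bipartite multigraph with a vertex $v^+$ for each
non-output $v$ of $H$ and a vertex $v^-$ for each non-input $v$ of $H$. Each edge $uv$ of $H$
gives a {\em real} edge $u^+v^-$. Each internal vertex $v$ gives two parallel edges
$\alpha_v,\beta_v$ joining $v^+$ and $v^-$. Every vertex ranks its incident edges strictly, as
follows.
\begin{itemize}
\item The vertex $v^+$ ranks $\alpha_v$ first, then its real edges, and $\beta_v$ last. If an edge
of $\cP$ leaves $v$, then it is the best of the real edges.
\item The vertex $v^-$ ranks $\beta_v$ first, then its real edges, and $\alpha_v$ last. If an edge
of $\cQ$ enters $v$, then it is the best of the real edges.
\end{itemize}
For inputs and outputs the edges $\alpha_v,\beta_v$ are absent. The rankings are otherwise
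arbitrary.

Given a matching, say that a vertex {\em wants} an incident edge if the vertex is unmatched or
ranks that edge above its matching edge. By the Gale--Shapley theorem \cite{gs}, there is a
matching $M$ in which no edge is wanted by both of its ends. (The deferred acceptance proof
applies unchanged to multigraphs, with proposals made along edges.)

{\bf The state.} Let $v$ be internal. If $v^+$ were unmatched, both ends would want $\beta_v$.
If $v^-$ were unmatched, both ends would want $\alpha_v$. So $v^+$ and $v^-$ are either matched
to each other, or both matched by real edges. Since $H$ is acyclic, the real edges of $M$ form
vertex-disjoint routes. This is a state in which $a$ and $b$ are idle. It has the following
property.

{\bf Fact.} If $v$ is idle and internal, and $u^+$ wants the real edge $u^+v^-$, then $v^+$ wants
all of its real edges.

Indeed, $M$ contains $\alpha_v$ or $\beta_v$. By stability $v^-$ does not want $u^+v^-$, so $M$
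contains $\beta_v$, which is the last choice of $v^+$.

{\bf The state blocks $(a,b)$.} Suppose not, and let $R$ be an idle chordless route from $a$ to
$b$. Take $x\in V(\cP)$ and $y\in V(\cQ)$ on $R$ as in $(*)$. Follow the path of $\cP$ backwards
from $x$ until first reaching a vertex $x'$ that is busy or an input. Follow the path of $\cQ$
forwards from $y$ until first reaching a vertex $y'$ that is busy or an output. As $x$ and $y$ are
idle and internal, $x'\neq x$ and $y'\neq y$. Let $\pi$ be the path in $H$ which follows $\cP$
from $x'$ to $x$, then $R$ from $x$ to $y$, and then $\cQ$ from $y$ to $y'$. All vertices of $\pi$
other than $x'$ and $y'$ are idle and internal, so no edge of $\pi$ is in $M$.

The first edge of $\pi$ is wanted by its tail. This is because $(x')^+$ is either unmatched or
matched by another real edge, and it prefers the edge of $\cP$ to all other real edges.
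Symmetrically, the last edge of $\pi$ is wanted by its head. Applying the Fact along $\pi$ shows
that every edge of $\pi$ is wanted by its tail. So the last edge is wanted by both of its ends, a
contradiction.
\end{proof}

\subsection{A counting inequality}

In Theorem \ref{thm:block} we are free to choose $\cP$ knowing only $b$, and $\cQ$ knowing only $a$.
This gives a necessary condition in which states do not appear at all.

\begin{thm}
In an $N\times N$ SNB network, assign an arbitrary vertex set $F_a$ to each input $a$ and an
arbitrary vertex set $B_b$ to each output $b$. Suppose that
\[
 \sum_a|F_a|+\sum_b|B_b|<N^2.
\]
Then there are a request $(a,b)$ and a chordless route from $a$ to $b$ on which every vertex of
$F_a$ occurs strictly before every vertex of $B_b$.
\label{thm:count}
\end{thm}
\begin{proof}
For each output $b$, let $\cP_b$ be an inclusion-maximal family of vertex-disjoint paths from inputs
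to $B_b$. It contains at most $|B_b|$ inputs, and it meets every path from an input to $B_b$.
Likewise, let $\cQ_a$ be a maximal family of vertex-disjoint paths from $F_a$ to outputs. At most
$\sum_b|B_b|$ requests have $a\in V(\cP_b)$, and at most $\sum_a|F_a|$ have $b\in V(\cQ_a)$. Fix a
request $(a,b)$ of neither kind.

Since no state blocks $(a,b)$, Theorem \ref{thm:block} gives a chordless route $R$ from $a$ to $b$ on
which no vertex of $\cP_b$ occurs at or before a vertex of $\cQ_a$. Suppose $u\in B_b$ occurred at or
before $v\in F_a$ on $R$. The prefix of $R$ ending at $u$ would meet $\cP_b$, and the suffix starting
at $v$ would meet $\cQ_a$. This contradicts the choice of $R$.
\end{proof}

\begin{ex}[The multilog network]
Let $N=d^n$ with $n$ even. The multilog network consists of $m$ Banyan planes, each with $n$ stages
of $d\times d$ crossbars, and each terminal is joined to every plane. It is SNB when
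$m\geq(1+1/d)\sqrt N-1$ \cite{hwang,nrln}. Among the links between stages $n/2$ and $n/2+1$, let
$F_a$ consist of those reachable from $a$, and let $B_b$ consist of those from which $b$ is reachable.
Each set has at most $m\sqrt N$ elements, and every route from $a$ to $b$ meets $F_a\cap B_b$. By
Theorem \ref{thm:count}, $m\geq\sqrt N/2$ is necessary. This remains true however consecutive stages
are rewired, even across planes.
\end{ex}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Analyzing strictly nonblocking networks of a given depth}
\label{sec:depth}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Throughout this section, $j=\lceil k/2\rceil$.

\subsection{Finding a route with large degrees}

Connectivity alone forces the out-degrees along some route to have product at least $N$.
Theorem \ref{thm:count} forces a product of order $N$ twice, once from each end of a route, with only
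one edge in common.

\begin{lmm}
Every $t\times t$ SNB network of depth at most $k$, $t\geq1$, has a route $R$ with
\[
 w(R)\geq\min_{1\leq p\leq j}\ p\,(t/2)^{1/p}.
\]
\label{lmm:heavy}
\end{lmm}
\begin{proof}
If $t\leq2$, the right side is at most $1$ and any route will do. Otherwise put $\theta=t/2>1$. By
Proposition \ref{prop:frontier}, the sets $F_a(\theta)$ and $B_b(\theta)$ have total size less than
$t^2$. Let $R=v_0\cdots v_l$ be the route given by Theorem \ref{thm:count}, with $v_0=a$ and $v_l=b$.

The longest prefix of $R$ with $D^+<\theta$ ends at some $v_i\in F_a(\theta)$. The longest suffix with
$D^-<\theta$ starts at some $v_{i'}\in B_b(\theta)$. By the choice of $R$ we have $i<i'$, and so
\[
 D^+(v_0\cdots v_{i+1})\geq\theta\quad\text{and}\quad D^-(v_i\cdots v_l)\geq\theta.
\]
These two products have $i+1$ and $l-i$ factors, a total of $l+1\leq k+1$. One of them thus has $p$
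factors, where $1\leq p\leq\lfloor(k+1)/2\rfloor=j$. By the AM--GM inequality its factors sum to at least
$p\,\theta^{1/p}$. They are the out-degrees of distinct vertices of $R$, or the in-degrees of distinct
vertices of $R$. In either case their sum is at most $w(R)$.
\end{proof}

\subsection{Specifying a family of networks}

For fixed $k$, Clos's networks already give the matching upper bound. To get a constant independent of
$k$ we use the construction of Bassalygo and Pinsker \cite{bp}, and include its short analysis.

\begin{lmm}
If $1\leq j\leq\ln N$, then $s_{2j-1}(N)\leq180\,jN^{1+1/j}$.
\label{lmm:upper}
\end{lmm}
\begin{proof}
For $j=1$ use a single crossbar, so let $j\geq2$. For every positive multiple $m$ of $4$ there is a
bipartite graph $X_m$, with $m$ vertices on each side and at most $10m$ edges, in which any $m/2$ left
vertices have more than $3m/4$ neighbors. To see this, let each left vertex pick $10$ right vertices
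independently and uniformly. The probability that some $m/2$ left vertices and some $m/4$ right vertices
span no edge is at most $4^m(3/4)^{5m}=(243/256)^m<1$.

Let $\rho=\lceil N^{1/j}\rceil$. Since $N^{1/j}\geq e$, we have $3\leq\rho\leq\frac32N^{1/j}$. Replacing
the factors of $(\rho-1)^j$ by $\rho$ one at a time, we find $\rho_1,\dots,\rho_j\in\{\rho-1,\rho\}$ whose
product $N'$ lies in $[N,\frac32N]$. Put $n_i=\rho_1\cdots\rho_i$. It suffices to build an $N'\times N'$
network.

For $1\leq i\leq j-1$, divide the inputs into consecutive blocks of $n_i$, and give each block a {\em bank}
of $4n_i$ new vertices at level $i$. Join each input to its entire level-$1$ bank. For $i\geq2$, divide each
level-$i$ bank into $\rho_i$ parts of size $4n_{i-1}$. Join the level-$(i-1)$ bank of each sub-block to each
of these parts by a copy of $X_{4n_{i-1}}$. Build the mirror image of all this on the output side. Finally,
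join each input-side bank of level $j-1$ to each output-side bank of level $j-1$ by a perfect matching. There
are $2j-1$ stages, each with at most $40N'\rho\leq90N^{1+1/j}$ edges.

Fix a state. At most a quarter of any bank is busy, because its busy vertices lie on distinct routes, each
having a terminal in the bank's block. We claim that an idle input $a$ reaches, by idle paths, more than half
of each of its banks. This is clear at level $1$. If it holds at level $i-1$, then the vertices reached there
are adjacent to more than three quarters of the bank at level $i$, and discarding the busy ones leaves more
than half. The same holds in reverse for an idle output $b$. Some edge of the matching between the last banks
of $a$ and $b$ therefore completes an idle route.
\end{proof}

\begin{thm}
If $j=\lceil k/2\rceil\leq\ln N$, then
\[
 \tfrac14\,jN^{1+1/j}\leq s_k(N)\leq180\,jN^{1+1/j}.
\]
\label{thm:depth}
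\end{thm}
\begin{proof}
The upper bound is Lemma \ref{lmm:upper}, since $2j-1\leq k$. The function $p\mapsto pN^{1/p}$ is decreasing on
$(0,\ln N]$. For $1\leq p\leq j$ and $1\leq t\leq N$ we thus have
\[
 p\left(\frac t2\right)^{1/p}=pN^{1/p}\left(\frac t{2N}\right)^{1/p}\geq jN^{1/j}\cdot\frac t{2N}.
\]
Apply Proposition \ref{prop:peel}, choosing each $R_t$ by Lemma \ref{lmm:heavy}. The size of the network is at
least $jN^{1/j}\sum_{t=1}^Nt/(2N)\geq\frac14jN^{1+1/j}$.
\end{proof}

\subsection{Some consequences of Theorem \ref{thm:depth}}

Once $\lceil k/2\rceil\geq\lfloor\ln N\rfloor$, the upper bound is $O(N\log N)$, and further stages cannot lower
this order \cite{shannon}. So the order of $s_k(N)$ is now known for all $k$ and $N$. For fixed depth we obtain
the following.

\begin{cor}
For every fixed $j\geq1$, both $s_{2j-1}(N)$ and $s_{2j}(N)$ are $\Theta(N^{1+1/j})$. In particular, Clos's
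$(2j-1)$-stage network is optimal up to a constant factor, even among networks with one more stage.
\end{cor}

Wide-sense nonblocking networks of fixed depth $j$ and size $O(N^{1+1/j}(\log N)^{1-1/j})$ exist \cite{ffp}. Giving
up control over the routing therefore costs exactly $j-1$ more stages.

\begin{cor}
For fixed $j\geq1$, the least depth at which size $N^{1+1/j+o(1)}$ is attainable is $2j-1$ for SNB networks, whereas
by \cite{py,ffp} it is $j$ for wide-sense nonblocking networks.
\end{cor}

\begin{rmk}
All our lower bounds carry over to the other environments of \cite{nrln}. An $f$-cast SNB network is SNB for unicast
requests. A multirate SNB network with unit link capacities is SNB for requests of rate $1$. Under the crosstalk-free
constraint, take the switching elements as the internal vertices; the bounds then count links.
\end{rmk}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
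\section{Analyzing strictly nonblocking networks of depth three}
\label{sec:three}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

To block a request in $C(n,2n-2,r)$, one occupies $n-1$ of its routes next to the input and the other $n-1$ next to
the output. This section carries out such an attack in an arbitrary network. We first show that, for most requests,
the adversary has a separate budget at each end. We then show how to divide the routes between the two budgets.

Fix an $N\times N$ SNB network and a number $0<\eta<1$. For an internal vertex $v$, let $x(v)$ be the number of inputs
in $\Gamma^-(v)$, and let $y(v)$ be the number of outputs in $\Gamma^+(v)$.

\subsection{Setting up a flow program and its dual}

A {\em fractional input linkage} assigns nonnegative weights to paths starting at inputs so that the {\em load} of
each vertex, the total weight of the paths containing it, is at most $1$.

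\begin{prop}
If an input $a$ has load less than $1$ in a fractional input linkage, then some input linkage avoids $a$ and contains
all vertices of load $1$.
\label{prop:round}
\end{prop}
\begin{proof}
Add a source joined to every input and a sink to which every original vertex is joined. Give the original vertices
capacity $1$. The fractional linkage defines a flow. By integrality of the flow polytope, this flow is a convex
combination, with positive coefficients, of integral flows. Each of these is an input linkage. All of them contain the
vertices of load $1$, and at least one avoids $a$.
\end{proof}

Let $c_v=\eta$ if $v$ is an input, and $c_v=1$ otherwise. For an output $b$, consider the following linear program and
its dual, where $\pi$ ranges over the paths from an input to a vertex of $\Gamma^-(b)$:
\begin{align}
 &\max\Bigl\{\sum_\pi z_\pi\ \Big|\ \sum_{\pi\ni v}z_\pi\leq c_v\ \ \forall v,\ \ z\geq0\Bigr\},
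 \label{eqn:primal}\\
 &\min\Bigl\{\sum_vc_v\gamma_v\ \Big|\ \sum_{v\in\pi}\gamma_v\geq1\ \ \forall\pi,\ \ \gamma\geq0\Bigr\}.
 \label{eqn:dual}
\end{align}
By the max-flow min-cut theorem, \eqref{eqn:dual} has an optimal solution which is the indicator of a vertex set $C_b$.
Let $Z_b$ be the set of inputs in $C_b$. The indicator of $\Gamma^-(b)$ is dual-feasible with value at most $d^-(b)$, so
\begin{equation}
 |Z_b|\leq d^-(b)/\eta.
 \label{eqn:Z}
\end{equation}
The same construction in the reversed network gives, for each input $a$, a set $Z_a$ of at most $d^+(a)/\eta$ outputs.

\begin{lmm}
Let $(a,b)$ be a request with $a\notin Z_b$ and $b\notin Z_a$. Then $ab$ is not an edge. Moreover, let
$S\subseteq\Gamma^+(a)$ and $T\subseteq\Gamma^-(b)$ be sets of internal vertices such that $S\cup T$ meets every route from
$a$ to $b$. Then
\[
 \max\Bigl\{\sum_{u\in S}\frac1{x(u)},\ \sum_{v\in T}\frac1{y(v)}\Bigr\}\geq1-\eta.
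\]
\label{lmm:budget}
\end{lmm}
\begin{proof}
Let $z$ be optimal for \eqref{eqn:primal}. As $a\notin C_b$, every path from $a$ to $\Gamma^-(b)$ contains a non-input vertex
of $C_b$. In particular $a\notin\Gamma^-(b)$. By complementary slackness, the non-input vertices of $C_b$ have load $1$
under $z$.

Suppose both sums are less than $1-\eta$. For each $u\in S$, with load $\ell(u)$ under $z$, add weight $(1-\ell(u))/x(u)$ to
each of the $x(u)$ one-edge paths from an input to $u$. Now every vertex of $S$ has load $1$. The other non-input vertices
keep their loads, and every input has load at most $\eta+\sum_{u\in S}1/x(u)<1$. Proposition \ref{prop:round} gives an input
linkage $\cP$ which avoids $a$, contains $S$, and meets every path from $a$ to $\Gamma^-(b)$. Symmetrically, there is an output
linkage $\cQ$ which avoids $b$, contains $T$, and meets every path from $\Gamma^+(a)$ to $b$.

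Consider any route from $a$ to $b$. If it contains $u\in S$, then $u\in V(\cP)$ and the suffix starting at $u$ meets $\cQ$. If it
contains $v\in T$, then $v\in V(\cQ)$ and the prefix ending at $v$ meets $\cP$. By Theorem \ref{thm:block} some state blocks
$(a,b)$, a contradiction.
\end{proof}

\subsection{Selecting a balanced vertex cover}

The next lemma is where the constant $4\sqrt2$ comes from. For vertex weights $\omega$, we write
$\omega(S)=\sum_{v\in S}\omega(v)$.

\begin{lmm}
Let $H$ be a bipartite graph with sides $U,W$ and positive vertex weights $\omega$, and define
\[
 \Phi(H)=|U|+|W|+2\sum_{uv\in E(H)}\omega(u)\omega(v).
\]
For every $\epsilon>0$ there are $S\subseteq U$ and $T\subseteq W$ such that $S\cup T$ meets every edge and
\[
 \max\{\omega(S),\omega(T)\}\leq e^{4\epsilon}\,\frac{\Phi(H)}8+\frac{\ln2}{\epsilon}.
\]
\label{lmm:cover}
\end{lmm}
\begin{proof}
Start with $S=T=\emptyset$, and repeat the following while edges remain. Discard the isolated vertices, and let $\Gamma$ denote
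neighborhoods in the current graph. Choose $v\in W$ minimizing $p=\omega(\Gamma(v))$, and $u\in U$ minimizing
$q=\omega(\Gamma(u))$. Then make one of two moves.
\begin{itemize}
\item {\bf Move 1.} Add $\Gamma(v)$ to $S$, and delete $\Gamma(v)\cup\{v\}$. This raises $\omega(S)$ by $p$.
\item {\bf Move 2.} Add $\Gamma(u)$ to $T$, and delete $\Gamma(u)\cup\{u\}$. This raises $\omega(T)$ by $q$.
\end{itemize}
Every deleted edge is covered. Move 1 deletes at least two vertices, and the edges it deletes contribute
$2\sum_{u'\in\Gamma(v)}\omega(u')\,\omega(\Gamma(u'))\geq2pq$ to $\Phi$. Move 2 is symmetric. So either move lowers $\Phi$ by at
least $2(1+pq)$.

We choose between the moves using the potential
\[
 \Psi=\frac1\epsilon\ln\left(e^{\epsilon\omega(S)}+e^{\epsilon\omega(T)}\right)\geq\max\{\omega(S),\omega(T)\},
\]
which is initially $(\ln2)/\epsilon$. It suffices to show that some move raises $\Psi$ by at most $e^{4\epsilon}(1+pq)/4$, since
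these amounts sum to at most $e^{4\epsilon}\Phi(H)/8$.

{\bf Case 1.} $\max\{p,q\}\geq4$. By symmetry, let $q\geq4$. Move 1 raises $\Psi$ by at most $p\leq pq/4$.

{\bf Case 2.} $p,q<4$. Let $\lambda=e^{\epsilon\omega(S)}/(e^{\epsilon\omega(S)}+e^{\epsilon\omega(T)})$. Move 1 raises $\Psi$ by
\[
 \frac1\epsilon\ln\bigl(1+\lambda(e^{\epsilon p}-1)\bigr)\leq e^{4\epsilon}\lambda p,
\]
and Move 2 raises it by at most $e^{4\epsilon}(1-\lambda)q$. The better of the two suffices, because
\[
 \min\{\lambda p,(1-\lambda)q\}\leq\sqrt{\lambda(1-\lambda)pq}\leq\frac{\sqrt{pq}}2\leq\frac{1+pq}4.\qedhere
\]
\end{proof}

The constant $1/8$ is best possible. A matching of $2n$ edges with unit weights has $\Phi=8n$, and every cover has at least $n$
vertices on some side. This is the configuration which the routes of a request form in a Clos network.

\subsection{Charging the crosspoints to the requests}

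\begin{thm}
We have $s_3(N)=4\sqrt2\,N^{3/2}+O(N^{5/4})$. Hence the $3$-stage Clos network is asymptotically optimal among all SNB networks
of depth at most $3$.
\label{thm:three}
\end{thm}
\begin{proof}
The upper bound is \eqref{eqn:clos}. For the lower bound, let $N$ be large and take an SNB network of depth at most $3$ and size
$\sigma$. We may assume $\sigma\leq6N^{3/2}$. Put $\eta=N^{-1/4}$ and $n=\sqrt{N/2}$.

For a request $(a,b)$, let $K_{ab}=\Gamma^+(a)\cap\Gamma^-(b)$ be the set of middle vertices of its routes of length $2$. Let
$H_{ab}$ be the graph formed by the middle edges $uv$ of its routes $auvb$ of length $3$. Let $U_{ab}$ be the set of tails of these
edges, and $W_{ab}$ the set of heads. A vertex in both sets would lie on a route of length $4$. So $H_{ab}$ is bipartite, with sides
$U_{ab}$ and $W_{ab}$. Give it the weights
\[
 \omega(u)=n/x(u)\quad(u\in U_{ab}),\qquad\omega(v)=n/y(v)\quad(v\in W_{ab}).
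\]

{\bf The total charge.} Since $2n^2=N$, we have
\[
 \Phi(H_{ab})=|U_{ab}|+|W_{ab}|+\sum_{uv\in E(H_{ab})}\frac N{x(u)y(v)}.
\]
Sum this over all requests. An edge $au$ from an input to an internal vertex accounts for the element $u$ of $U_{ab}$ for at most
$N$ outputs $b$. The same holds for edges from internal vertices to outputs. An edge $uv$ between internal vertices lies in
$H_{ab}$ for exactly $x(u)y(v)$ requests. So every edge of the network contributes at most $N$, and
\begin{equation}
 \sum_{a,b}\Phi(H_{ab})\leq N\sigma.
 \label{eqn:charge}
\end{equation}

{\bf Most requests are good.} Call $(a,b)$ {\em good} if
\[
 a\notin Z_b,\qquad b\notin Z_a,\qquad\text{and}\qquad\sum_{v\in K_{ab}}\frac1{x(v)}\leq\eta.
\]
By \eqref{eqn:Z} and its mirror image, each of the first two conditions fails for at most $\sigma/\eta$ requests. So does the third,
because an internal vertex $v$ lies in $K_{ab}$ for exactly $x(v)y(v)$ requests, and hence
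\[
 \sum_{a,b}\sum_{v\in K_{ab}}\frac1{x(v)}\leq\sum_{v\text{ internal}}y(v)\leq\sigma.
\]
Thus at least $N^2-18N^{7/4}$ requests are good.

{\bf The charge of a good request.} Let $(a,b)$ be good, and let $S,T$ be given by Lemma \ref{lmm:cover} for $H_{ab}$ with
$\epsilon=\eta$. There is no route of length $1$ from $a$ to $b$, so $(S\cup K_{ab})\cup T$ meets every route from $a$ to $b$.
Lemma \ref{lmm:budget}, applied to $S\cup K_{ab}$ and $T$, gives $\max\{\omega(S),\omega(T)\}\geq(1-2\eta)n$. Therefore
\[
 \Phi(H_{ab})\geq8e^{-4\eta}\left((1-2\eta)n-\frac{\ln2}\eta\right)=4\sqrt2\,N^{1/2}-O(N^{1/4}).
\]
Summing over the good requests and using \eqref{eqn:charge}, we get
\[
 \sigma\geq\frac{N^2-18N^{7/4}}N\left(4\sqrt2\,N^{1/2}-O(N^{1/4})\right)=4\sqrt2\,N^{3/2}-O(N^{5/4}).\qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Analyzing strictly nonblocking networks of unrestricted depth}
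\label{sec:unbounded}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The proof of Lemma \ref{lmm:heavy} controls the out-degrees on the first part of a route and the in-degrees on the second part. When
the network has few vertices, a larger choice of $F_a$ and $B_b$ controls both degrees on both parts.

\subsection{Finding a route with large degrees}

\begin{lmm}
Consider a $t\times t$ SNB network, $t\geq1$, with at most $\nu$ vertices, and let $\theta=t^2/(4\nu)$. Some route $R$ satisfies
\[
 w(R)+3\log_2w(R)\geq6\log_2\theta.
\]
\label{lmm:heavy2}
\end{lmm}
\begin{proof}
If $\theta\leq1$ any route will do, so let $\theta>1$. Define
\begin{align*}
 F_a&=F_a(\theta)\cup\{v\mid\text{some path from $a$ to $v$ has }D^-<\theta\},\\
 B_b&=B_b(\theta)\cup\{v\mid\text{some path from $v$ to $b$ has }D^+<\theta\}.
\end{align*}
Fix a vertex $v$. Inputs have in-degree $0$, so no path from an input to $v$ is a proper suffix of another. By Proposition
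\ref{prop:kraft}, fewer than $\theta$ of these paths have $D^-<\theta$. Together with Proposition \ref{prop:frontier} and
$2t\leq\nu$, this gives
\[
 \sum_a|F_a|\leq t\theta+\nu\theta\leq\tfrac38t^2.
\]
The same bound holds for $\sum_b|B_b|$. Let $R=v_0\cdots v_l$ be the chordless route given by Theorem \ref{thm:count}, with $v_0=a$
and $v_l=b$.

Paths of length $0$ show that $a\in F_a$ and $b\in B_b$. Let $v_i$ be the last vertex of $R$ in $F_a$. Then $i<l$, and none of
$v_0,\dots,v_i$ is in $B_b$. Put $\pi_1=v_0\cdots v_{i+1}$ and $\pi_2=v_i\cdots v_l$. We have $D^-(\pi_1)\geq\theta$ because
$v_{i+1}\notin F_a$. We also have $D^+(\pi_1)\geq\theta$, since otherwise the longest prefix with $D^+<\theta$ would end in
$F_a(\theta)$ after $v_i$. Symmetrically, $D^+(\pi_2)\geq\theta$ and $D^-(\pi_2)\geq\theta$. The paths $\pi_1$ and $\pi_2$ share only
the edge $v_iv_{i+1}$, so multiplying the four inequalities gives
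\[
 \theta^4\leq D^+(R)\,D^-(R)\,d^+(v_i)\,d^-(v_{i+1})\leq D^+(R)\,D^-(R)\,w(R)^2.
\]
Every positive integer $d$ satisfies $d^3\leq2^{2d-1}$, that is, $d-\frac12\geq\frac32\log_2d$. Since $R$ is chordless, exactly $l$
edges have both ends on $R$. Hence
\[
 w(R)=\sum_{h=0}^{l-1}\bigl(d^+(v_h)+d^-(v_{h+1})-1\bigr)\geq\frac32\log_2\bigl(D^+(R)\,D^-(R)\bigr)
 \geq6\log_2\theta-3\log_2w(R).\qedhere
\]
\end{proof}

\subsection{Separating strictly nonblocking from rearrangeable networks}

\begin{thm}
We have $s(N)\geq6N\log_2N-O(N\log\log N)$.
\label{thm:unbounded}
\end{thm}
\begin{proof}
Let $N$ be large and put $L=6\log_2N$. Take an $N\times N$ SNB network without isolated vertices. We may assume that its size is at
most $NL$, so that it has at most $\nu=2NL$ vertices. Apply Proposition \ref{prop:peel}, choosing each $R_t$ by Lemma
\ref{lmm:heavy2} with $\theta_t=t^2/(8NL)$. Then
\[
 w(R_t)\geq6\log_2\theta_t-3\log_2L.
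\]
Indeed, this follows from the lemma if $w(R_t)\leq L$, and from $\theta_t\leq N$ otherwise. The size of the network is therefore at
least
\[
 12\log_2N!-6N\log_2(8NL)-3N\log_2L=6N\log_2N-O(N\log\log N).\qedhere
\]
\end{proof}

Rearrangeable networks of size $(6+o(1))N\log_3N$ exist \cite{benes,pip78}. We conclude the following.

\begin{cor}
The minimum size of an $N\times N$ strictly nonblocking network is at least $\log_23-o(1)$ times the minimum size of an $N\times N$
rearrangeable network, where $\log_23>1.58$.
\end{cor}

\end{document}
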